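\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,times}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\TV}{{\rm TV}}
\newcommand{\Fr}{{\rm F}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\bX}{{\bf X}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bsigma}{{\boldsymbol\sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\quad}
\newcommand{\myendproof}{\hfill$\square$}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{As}[Th]{Assumption}

\title{Optimal dimension-free rates for estimating\\ the spectrum of a covariance matrix}
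\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the minimax rate for estimating the eigenvalues of a covariance matrix $\Sigma$ from $n$ observations, for all sample sizes and all dimensions. Over matrices with $\|\Sigma\|\le1$ and $\Tr(\Sigma)\le r$, the optimal Euclidean error is of order $\sqrt r\,h$, where $h=\log(1+\sqrt{r/n})/\log(er)$. For $r\le n$, this is smaller than the worst-case error of the sample eigenvalues by exactly a factor of order $\log(er)$. The same procedure estimates all traces $\Tr f(\Sigma)$ with $f$ of smoothness $s\ge2$ at the optimal rate $\sqrt{r/n}+rh^s$. The upper bounds need only a variance bound for quadratic forms of the data, and the lower bounds hold for Gaussian data. When $n$ is a power $d^\theta$ of the dimension, $0<\theta<1$, we also find the exact limit of the minimax risk for every continuous $f$, apart from a discrete set of critical exponents. It equals the error of the best approximation of $f$ by polynomials of degree $\lfloor 2/(1-\theta)\rfloor$.
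\end{abstract}

\section{Introduction}
\label{sec:intro}

The eigenvalues of a covariance matrix determine how much variance principal components can explain, the entropy of a Gaussian model, and the effective rank that governs most modern bounds in multivariate statistics. Let $\bX,\bX_1,\dots,\bX_n$ be i.i.d.\ centered vectors in $\R^d$ with covariance $\Sigma$, and let $\bsigma=(\sigma_1,\sigma_2,\dots)$ list the eigenvalues of $\Sigma$ in non-increasing order. We ask how accurately $\bsigma$ can be recovered from the sample.

The usual estimate is the spectrum of $\widehat\Sigma=n^{-1}\sum_i\bX_i\bX_i^\top$. The error of this matrix is well understood in terms of the effective rank $\mathtt r(\Sigma)=\Tr(\Sigma)/\|\Sigma\|$. See \citet{kl17} and \citet{han22} for the operator norm, and \citet{bunea15} for the Frobenius norm. \citet*{pns23} proved that the Frobenius error concentrates. For a large class of distributions,
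\begin{equation}
\label{eq:pns}
\|\widehat\Sigma-\Sigma\|_\Fr=(1+o_{\mathbb P}(1))\,\frac{\Tr(\Sigma)}{\sqrt n}
\qquad\text{as }\mathtt r(\Sigma)\to\infty,\quad n/\mathtt r(\Sigma)^6\to\infty .
\end{equation}
By the Hoffman--Wielandt inequality, the left-hand side bounds the Euclidean error of the sample eigenvalues, with equality when $\Sigma$ is a multiple of the identity. So the sample eigenvalues can inherit the whole error \eqref{eq:pns}, although $\bsigma$ has only $d$ entries. Since this error is mostly a bias, one may hope to remove a large part of it.

Many procedures try to do so by inverting the Marchenko--Pastur equation \citep{elkaroui08,mestre08,bai10,lw15}. Their classical guarantees are asymptotic, with $d/n$ tending to a constant, and fast rates are available for models with finitely many distinct eigenvalues or for analytic test functions. \citet{kv17} gave a finite-sample bound for an arbitrary spectrum. For $\|\Sigma\|\le1$ and a linear model with independent coordinates, their moment method satisfies a bound of the form
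\begin{equation}
\label{eq:kv}
\E\,\frac1d\sum_{j=1}^d|\widehat\sigma_j-\sigma_j|\le k^{Ck}\,\frac{d^{k/2-1}}{n^{k/2}}+\frac Ck+\frac1d,\qquad k\ge2 .
\end{equation}
This gives consistency with $n=o(d)$, and the rate $\log\log d/\log d$ for $n=d$. In the dimension-free setting, \citet{kol24} studied the traces $\Tr f(\Sigma)$. For Gaussian data with $\|\Sigma\|\lesssim1$ and $\Tr(\Sigma)\le r\lesssim n$, and for $f$ of integer smoothness $s\ge3$, his estimator has error at most of order
\begin{equation}
\label{eq:kol}
\sqrt{r/n}+r\big(\sqrt{r/n}\big)^{s}.
\end{equation}
To our knowledge, the optimal rates were not known in either problem, even for Gaussian data with $n=d$.

\step{Contribution.}
We solve both problems. Put
\begin{equation}
\label{eq:h}
\gamma=\sqrt{r/n},\qquad h=h(n,r)=\frac{\log(1+\gamma)}{\log(er)} .
\end{equation}
For all $n\ge1$ and $r\ge1$, over distributions in any dimension with $\|\Sigma\|\le1$ and $\Tr(\Sigma)\le r$, we prove that
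\[
\inf_{\check\bsigma}\,\sup\,\E\|\check\bsigma-\bsigma\|\asymp\sqrt r\,h
\]
(Theorems \ref{th:upper} and \ref{th:lower}). The only condition on the data is a variance bound for quadratic forms, which is weaker than every assumption in \citet{pns23}. For $r\le n$ the rate equals $r/(\sqrt n\log(er))$. Thus a logarithmic factor of the error \eqref{eq:pns} can be removed from the eigenvalues, and no more. The optimal form of \eqref{eq:kv} is $h(n,d)$, and the optimal form of \eqref{eq:kol} is $\gamma+rh^s$. One estimator attains all these rates. For $n=o(d)$, Theorem \ref{th:exact} goes beyond rates and describes the minimax risk of each individual trace functional.

Our results are matrix analogues of known results on non-smooth functionals and on discrete distributions \citep{lns99,cailow11,vv11,wuyang16,hjw18}. We borrow their general scheme: polynomial approximation for upper bounds, and priors with matching moments for lower bounds. The unbiased cycle statistics that we use go back to \citet{lnw14} and \citet{kv17}, and weighted matching of Chebyshev moments appears in \citet{musco25}. The scheme does not apply directly, because the unknown eigenvectors couple all the eigenvalues. Two arguments overcome this. The first is a dimension-free variance bound for the symmetrized cycle statistics, which has no factor $k^{Ck}$ (Proposition \ref{prop:variance}). The second changes the spectrum one eigenvalue at a time, which reduces the lower bound to a rank-one computation (Lemma \ref{lem:spikes}).

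\step{Motivation.}
\citet{pns23} were motivated by tests and confidence sets. They observed that a departure from a hypothesized covariance can be detected in the Frobenius norm far below the estimation error. For a multiple of the identity, the gain is a factor $\sqrt d$. It is natural to ask whether other features of the spectrum can be estimated with a polynomial gain. Corollary \ref{co:w1} shows that this already fails for the nuclear distance to a multiple of the identity, where the gain for $d\le n$ is exactly $\log(ed)$.

\step{Notation.}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_\Fr$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms. Sequences of eigenvalues are padded with zeros. The counting measure of the nonzero eigenvalues of $\Sigma$ is $\mu_\Sigma$. We put $(n)_m=n(n-1)\cdots(n-m+1)$. The Chebyshev polynomials are $T_k(\cos t)=\cos kt$, and $f[x_1,\dots,x_m]$ is a divided difference. The error of the best uniform approximation of $f$ on an interval $I$ by polynomials of degree at most $k$ is $E_k(f;I)$. For $s\ge1$ and $l=\lceil s\rceil-1$, the class $\cF_s$ consists of the functions on $[0,1]$ such that $f(0)=0$, the derivatives of orders $0,\dots,l$ are bounded by one, and $f^{(l)}$ is $(s-l)$-H\"older with constant one. The constants $c$ and $C$, and those hidden in $\lesssim$ and $\asymp$, depend only on $s$ and on the parameter $\alpha$ below, unless stated otherwise.

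\step{Paper structure.}
Section \ref{sec:main} describes the estimator and states the results. Section \ref{sec:proofs} contains their proofs. Three lemmas are proved in the Appendix.

\section{Main results}
\label{sec:main}

We fix $\alpha\ge2$ and impose one condition on the data.

\begin{As}
\label{as:var}
For every symmetric matrix $V$, we have $\Var(\bX^\top V\bX)\le\alpha\|\Sigma^{1/2}V\Sigma^{1/2}\|_\Fr^2$.
\end{As}

By the Cauchy--Schwarz inequality, this follows from Assumption 2.5 of \citet{pns23}, the weakest one in that paper. Gaussian vectors satisfy it with $\alpha=2$. It also holds for linear images of vectors with independent standardized coordinates and bounded fourth moments, which is the model of \citet{kv17}. For $r\ge1$, let $\cP(r)$ be the class of centered distributions, in any dimension, that satisfy Assumption \ref{as:var}, $\|\Sigma\|\le1$ and $\Tr(\Sigma)\le r$. If $\|\Sigma\|=1$, the last condition says that the effective rank is at most $r$.

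For a polynomial $P(x)=\sum_{l=1}^ka_lx^l$ with $k\le n$, define
\begin{equation}
\label{eq:U}
U(P)=\sum_{l=1}^k\frac{a_l}{(n)_l}\sum_{i_1,\dots,i_l\text{ distinct}}\Tr\big(\bX_{i_1}\bX_{i_1}^\top\cdots\bX_{i_l}\bX_{i_l}^\top\big).
\end{equation}
This is an unbiased estimate of $\Tr P(\Sigma)$. Its variance is controlled by the derivatives of $P(x^2)$, whatever the size of the coefficients $a_l$.

\begin{Prop}
\label{prop:variance}
Let $g(x)=P(x^2)$ and $M_m=\max_{|x|\le1}|g^{(m)}(x)|$. For every distribution in $\cP(r)$,
\[
\Var\big(U(P)\big)\le\sum_{m=1}^k\left(\frac{e\alpha(r+2m)}n\right)^m\left(\frac{M_m}{m!}\right)^2 .
\]
\end{Prop}

We now construct the estimator. With $\gamma$ and $h$ as in \eqref{eq:h}, let
\[
P_k(x)=1-T_k(1-x/2),\qquad v_k=\min\{1,k\gamma\}\,(1+C_0\gamma)^k,\qquad K=\left\lfloor\frac1{10C_0h}\right\rfloor,
\]
where $C_0=C_0(\alpha)\ge1$ is the constant of Lemma \ref{lem:cheb}. For a finite measure $\mu$ on $(0,1]$, put
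\begin{equation}
\label{eq:D}
\cD(\mu)=\sum_{k=1}^K\left(\frac1{k^2}+\frac1K\right)\frac1{v_k^2}\left(U(P_k)-\int P_k\,\rmd\mu\right)^2 .
\end{equation}
Among the measures with $\int x\,\rmd\mu\le r$, choose $\widehat\mu$ measurably so that $\cD(\widehat\mu)\le\inf\cD+1$. This is a convex problem. If $K=0$, take $\widehat\mu=0$. The estimated eigenvalues are the quantiles
\begin{equation}
\label{eq:quantiles}
\widehat\sigma_j=\sup\big\{x>0:\ \widehat\mu([x,1])\ge j-1/2\big\},\qquad \sup\varnothing=0 .
\end{equation}
The procedure uses $r$ and $\alpha$, but it depends neither on $d$ nor on the smoothness $s$.

\begin{Th}
\label{th:upper}
Let $n\ge1$ and $r\ge1$. For every distribution in $\cP(r)$,
\begin{equation}
\label{eq:upper1}
\E\|\widehat\bsigma-\bsigma\|\lesssim\sqrt r\,h .
\end{equation}
Moreover, for every $s\ge2$,
\begin{equation}
\label{eq:upper2}
\E\sup_{f\in\cF_s}\left|\int f\,\rmd\widehat\mu-\Tr f(\Sigma)\right|\lesssim\sqrt{\frac rn}+rh^s .
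\end{equation}
\end{Th}

Neither bound can be improved, even for well-conditioned Gaussian models and even if $f$ is known in advance.

\begin{Th}
\label{th:lower}
Let $n\ge1$, $r\ge1$ and $d=\lfloor r\rfloor$. Let the suprema below run over the laws $\mathcal N({\bf 0},\Sigma)$ with $I_d/4\preceq\Sigma\preceq I_d$, and the infima over all estimators. Then
\[
\inf_{\check\bsigma}\sup_\Sigma\E\|\check\bsigma-\bsigma\|\ge\frac1{\sqrt d}\inf_{\check\bsigma}\sup_\Sigma\E\sum_{j=1}^d|\check\sigma_j-\sigma_j|\gtrsim\sqrt r\,h .
\]
For every $s\ge1$,
\[
\sup_{f\in\cF_s}\inf_{\check T}\sup_\Sigma\E\big|\check T-\Tr f(\Sigma)\big|\gtrsim\sqrt{\frac rn}+rh^s .
\]
\end{Th}

For $r\le n$, the second term of \eqref{eq:kol} can therefore be divided by $\log^s(er)$, and by nothing larger. The classical rate $\sqrt{r/n}$ is attainable over $\cF_s$, $s\ge2$, if and only if $r^{s+1}\lesssim n^{s-1}\log^{2s}(er)$. In a given dimension, the two theorems yield the optimal version of \eqref{eq:kv}.

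\begin{Co}
\label{co:w1}
Let the suprema run over the centered distributions on $\R^d$ that satisfy Assumption \ref{as:var} and $\|\Sigma\|\le1$. For all $n$ and $d$,
\[
\inf_{\check\bsigma}\sup\E\,\frac1d\sum_{j=1}^d|\check\sigma_j-\sigma_j|
\asymp\inf_{\check T}\sup\E\left|\check T-\frac1d\Big\|\Sigma-\frac12I_d\Big\|_*\right|
\asymp\frac{\log(1+\sqrt{d/n})}{\log(ed)} .
\]
\end{Co}

In particular, the rate for $n=d$ is $1/\log d$. To reach an accuracy $\eps$ below a small constant, one needs $d^{1-\Theta(\eps)}$ observations if $\eps\gg1/\log d$, and of order $d/(\eps\log d)^2$ observations if $\eps\ll1/\log d$.

When $n=o(d)$, our arguments do not lose the leading constant. Fix $\beta\in(0,1)$ and a continuous function $f$ on $[\beta,1]$. Define
\[
R_{n,d}(f)=\inf_{\check T}\sup\E\Big|\check T-\frac1d\Tr f(\Sigma)\Big|,
\]
where the supremum runs over the centered distributions on $\R^d$ that satisfy Assumption \ref{as:var} and $\beta I_d\preceq\Sigma\preceq I_d$.

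\begin{Th}
\label{th:exact}
Let $n\to\infty$ and $n/d\to0$, and put $\kappa=2\log d/\log(d/n)$. For every $\eps\in(0,1)$ and all sufficiently large $n$,
\[
(1-\eps)\,E_{\lfloor(1+\eps)\kappa\rfloor}(f;[\beta,1])-d^{-\eps/2}\le R_{n,d}(f)\le E_{\lfloor(1-\eps)\kappa\rfloor}(f;[\beta,1])+d^{-\eps/2}.
\]
In particular, if $n=d^{\theta+o(1)}$ with $\theta\in(0,1)$, and $2/(1-\theta)$ is not an integer, then
\[
R_{n,d}(f)\to E_{\lfloor2/(1-\theta)\rfloor}(f;[\beta,1]).
\]
The same holds if the supremum is restricted to Gaussian laws.
\end{Th}

The limiting risk is thus a step function of $\theta$, whose jumps lie at the points $1-2/k$. These exponents are known as thresholds for the individual moments $\Tr(\Sigma^k)$ \citep{lw16,kv17}. Theorem \ref{th:exact} shows that, in the worst case, the sample reveals nothing about the spectrum beyond these moments. For example, the normalized log-determinant cannot be estimated consistently from $d^\theta$ observations for any $\theta<1$.

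\begin{Rem}
The statistic \eqref{eq:U} is expensive to compute. One may instead split the sample into $K$ groups of size $\lfloor n/K\rfloor$, and use the $K$ group covariances in place of the matrices $\bX_i\bX_i^\top$. The proof of Proposition \ref{prop:variance} applies with $(n,\alpha)$ replaced by $(K,\alpha/\lfloor n/K\rfloor)$, so only the constants change. Dynamic programming over subsets of groups, as in colour coding \citep{ayz95}, then gives all the $U(P_k)$ with $O(K2^K)$ matrix products. This number is polynomial in $r$ when $n\lesssim r$. We do not claim an efficient algorithm for $n\gg r$.
\end{Rem}

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:variance}}

We work in an eigenbasis of $\Sigma$, and put $x_j=\sqrt{\sigma_j}$ and $Y_i=\bX_i\bX_i^\top-\Sigma$.

\step{Step 1: Hoeffding's decomposition.}
Define the $m$-linear form
\[
B_m(H_1,\dots,H_m)=\frac1m\sum_{j_1,\dots,j_m}P'[\sigma_{j_1},\dots,\sigma_{j_m}]\,(H_1)_{j_1j_2}(H_2)_{j_2j_3}\cdots(H_m)_{j_mj_1}.
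\]
The part of $\Tr P(\Sigma+H)$ that is homogeneous of degree $m$ in $H$ equals $B_m(H,\dots,H)$. To see this, expand $P'(\Sigma+tH)$ in divided differences in the identity $\frac{\rmd}{\rmd t}\Tr P(\Sigma+tH)=\Tr\big(P'(\Sigma+tH)H\big)$.

Let $\overline B_m$ be the symmetrization of $B_m$. Substitute $\bX_i\bX_i^\top=\Sigma+Y_i$ into \eqref{eq:U}. A symmetric multilinear form is determined by its diagonal, so
\[
U(P)-\Tr P(\Sigma)=\sum_{m=1}^k\binom nm^{-1}\sum_{i_1<\dots<i_m}\overline B_m(Y_{i_1},\dots,Y_{i_m}).
\]
The $Y_i$ are independent and centered, so the summands are uncorrelated. Hence
\begin{equation}
\label{eq:hoeffding}
\Var\big(U(P)\big)=\sum_{m=1}^k\binom nm^{-1}\E\,\overline B_m(Y_1,\dots,Y_m)^2 .
\end{equation}

\step{Step 2: passing to Gaussian matrices.}
Let $Z_1,\dots,Z_m$ be independent copies of a centered symmetric Gaussian matrix $Z$ with $\E Z_{ab}Z_{cd}=(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})/2$. Put $G_i=\Sigma^{1/2}Z_i\Sigma^{1/2}$. Assumption \ref{as:var} says that $\E(\Tr VY_i)^2\le\alpha\,\E(\Tr VG_i)^2$ for every symmetric $V$. Since $\overline B_m$ is linear in each argument, we can replace the arguments one at a time. This gives
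\begin{equation}
\label{eq:replace}
\E\,\overline B_m(Y_1,\dots,Y_m)^2\le\frac{\alpha^m}{m!}\sum_{\pi}\E\,B_m(G_1,\dots,G_m)B_m(G_{\pi(1)},\dots,G_{\pi(m)}),
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,m\}$.

\step{Step 3: a bound on the coefficients.}
Write the divided difference as an integral over a large circle, and substitute $z=\zeta^2$. A circle in $\zeta$ covers the circle in $z$ twice, so
\[
P'[\sigma_{j_1},\dots,\sigma_{j_m}]\prod_{l=1}^mx_{j_l}
=\frac1{4\pi{\rm i}}\oint g'(\zeta)\prod_{l=1}^m\frac12\left(\frac1{\zeta-x_{j_l}}-\frac1{\zeta+x_{j_l}}\right)\rmd\zeta .
\]
The right-hand side is one half of a signed average of the numbers $g'[\pm x_{j_1},\dots,\pm x_{j_m}]$. Each of them is at most $M_m/(m-1)!$ in absolute value. Consequently,
\[
B_m(G_1,\dots,G_m)=\sum_{j_1,\dots,j_m}b_{j_1\dots j_m}\prod_{l=1}^mx_{j_l}(Z_l)_{j_lj_{l+1}},\qquad|b_{j_1\dots j_m}|\le\frac{M_m}{2\,m!},
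\]
where $j_{m+1}=j_1$. All covariances of the entries of $Z$ are nonnegative. The sum in \eqref{eq:replace} is therefore at most $(M_m/(2\,m!))^2\,\mathcal W_m$, where
\[
\mathcal W_m=\sum_\pi\E\,\Tr\big(\Sigma^{1/2}Z_1\cdots\Sigma^{1/2}Z_m\big)\Tr\big(\Sigma^{1/2}Z_{\pi(1)}\cdots\Sigma^{1/2}Z_{\pi(m)}\big).
\]

\step{Step 4: counting the gluings.}
Represent each of the two traces by an $m$-gon, whose sides carry the factors $Z$ and whose corners carry the factors $\Sigma^{1/2}$. The $2m$ ends of the sides of the first polygon have two perfect matchings: $\mathfrak e$ joins the ends of a side, and $\mathfrak v$ joins the ends that meet at a corner. Define $\mathfrak e'$ and $\mathfrak v'$ in the same way for the second polygon.

By the covariance formula for $Z$, the quantity $2^m\mathcal W_m$ is a sum over the bijections $\psi$ between the two sets of ends that map $\mathfrak e$ to $\mathfrak e'$. The term of $\psi$ is a product over the cycles of $\mathfrak v\cup\psi^{-1}(\mathfrak v')$. A cycle with $2l$ corners contributes $\Tr(\Sigma^l)\le r$.

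Suppose that $\psi_1^{-1}(\mathfrak v')=\psi_2^{-1}(\mathfrak v')$. Then $\psi_2\psi_1^{-1}$ preserves both $\mathfrak e'$ and $\mathfrak v'$, so it is determined by the image of a single end. Hence each matching arises from at most $2m$ bijections, and
\[
2^m\mathcal W_m\le2m\sum_{\mathfrak m}r^{\,\#\text{cycles}(\mathfrak v\cup\mathfrak m)}=2m\cdot r(r+2)\cdots(r+2m-2).
\]
Here $\mathfrak m$ runs over all perfect matchings of $2m$ points. The identity follows by induction, because exactly one of the $2m-1$ possible partners of a given point closes a cycle at once.

We combine this with \eqref{eq:hoeffding} and \eqref{eq:replace}. It remains to use $m2^{-m}\le1$ and $(n)_m\ge(n/e)^m$.
\myendproof

\subsection{Proof of Theorem \ref{th:upper}}

If $K=0$, then $h\gtrsim1$. Both claims then follow from $\|\bsigma\|^2\le r$ and $|f(x)|\le x$. So assume that $K\ge1$, in which case $K\asymp1/h$. Put $\bar\gamma=\min\{1,\gamma\}$. We use the elementary bounds
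\begin{equation}
\label{eq:elementary}
\bar\gamma\le2h\log(er),\qquad K\le\sqrt n,\qquad(1+C_0\gamma)^K\le(1+\gamma)^{C_0K}\le(er)^{1/10}.
\end{equation}
The second follows from $1/h\le4\sqrt n$. For $\gamma\le1$, this holds because $\log(1+\gamma)\ge\gamma\log2$. For $\gamma\ge1$, it holds because $\log(er)=\log(en)+2\log\gamma$.

\step{Step 1: the Chebyshev moments.}
Proposition \ref{prop:variance} has the following consequence, proved in Appendix \ref{app:cheb}.

\begin{Lem}
\label{lem:cheb}
There is $C_0=C_0(\alpha)\ge1$ such that $\Var(U(P_k))\lesssim v_k^2$ for all $1\le k\le\sqrt n$ and all distributions in $\cP(r)$.
\end{Lem}

It follows that $\E\,\cD(\mu_\Sigma)\lesssim1$. Let $\Delta_k=\int P_k\,\rmd(\widehat\mu-\mu_\Sigma)$. The measure $\mu_\Sigma$ is admissible in \eqref{eq:D}, so
\begin{equation}
\label{eq:S}
\cS:=\sum_{k=1}^K\left(\frac1{k^2}+\frac1K\right)\frac{\Delta_k^2}{v_k^2}\le2\cD(\widehat\mu)+2\cD(\mu_\Sigma)\le4\cD(\mu_\Sigma)+2,\qquad\E\,\cS\lesssim1 .
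\end{equation}

\step{Step 2: from moments to eigenvalues.}
The next lemma is deterministic. Its proof in Appendix \ref{app:inverse} uses the fact that $\mu_\Sigma$ has integer masses, which limits how far an eigenvalue can move across a spectral gap.

\begin{Lem}
\label{lem:inverse}
Let $\|\Sigma\|\le1$, $\Tr(\Sigma)\le r$ and $K\ge1$. Let $\widehat\mu$ be any finite measure on $(0,1]$ with $\int x\,\rmd\widehat\mu\le r$, and define $\widehat\bsigma$ by \eqref{eq:quantiles}. Then
\[
\|\widehat\bsigma-\bsigma\|\lesssim\frac{\sqrt r}K+\sum_{k=1}^K\frac{\Delta_k^2}{k^2}.
\]
\end{Lem}

By \eqref{eq:elementary}, we have $v_k/k\le\bar\gamma(er)^{1/10}$ for $k\le K$. Hence \eqref{eq:S} gives
\[
\E\sum_{k=1}^K\frac{\Delta_k^2}{k^2}\le K\bar\gamma^2(er)^{1/5}\,\E\,\cS\lesssim h\,r^{1/5}\log^2(er)\lesssim\sqrt r\,h .
\]
This proves \eqref{eq:upper1}.

\step{Step 3: smooth functionals.}
We use the following theorem of \citet{gop67}. If $f\in C^l[-1,1]$ and $K\ge4l+5$, there is a polynomial $Q$ of degree at most $K$ such that
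\[
|f(y)-Q(y)|\le C_l\,\rho^l\,\omega(f^{(l)},\rho),\qquad\rho=\sqrt{1-y^2}/K,
\]
where $\omega$ is the modulus of continuity. If $K<4\lceil s\rceil+1$, then $h\gtrsim1$ and \eqref{eq:upper2} is trivial, so we exclude this case.

Extend $f\in\cF_s$ to $[0,4]$ with a comparable H\"older norm. We obtain a polynomial $Q$ of degree at most $K$ with
\begin{equation}
\label{eq:gop}
|f(x)-Q(x)|\lesssim(\sqrt x/K)^s,\qquad 0\le x\le4 .
\end{equation}
Since $s\ge2$, the integrals of $|f-Q|$ with respect to $\mu_\Sigma$ and $\widehat\mu$ are at most of order $rK^{-s}\asymp rh^s$.

As $Q(0)=0$, we can write $Q=\sum_{k=1}^Kc_kP_k$. Note that $P_k(2-2\cos t)=1-\cos kt$. By \eqref{eq:gop} and Parseval's identity, the vector $(-c_k)_{k\ge1}$ is within $CK^{-s}$ in $\ell_2$ of the cosine coefficients of $f(2-2\cos t)$. This periodic function has smoothness $s\ge2$. Parseval's identity and Jackson's theorem therefore give
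\[
\sum_{k\le K}k^4c_k^2\lesssim1,\qquad\sum_{1/\gamma<k\le K}c_k^2\lesssim\bar\gamma^{2s}.
\]
For $k\le1/\gamma$, we have $v_k\lesssim k\gamma$. For all $k\le K$, we have $v_k\le(er)^{1/10}$. Apply the Cauchy--Schwarz inequality with the weights $k^{-2}$ in the first range and $K^{-1}$ in the second:
\[
\Big(\sum_{k\le K}c_k\Delta_k\Big)^2\le\cS\Big(\sum_{k\le1/\gamma}c_k^2k^2v_k^2+K\sum_{k>1/\gamma}c_k^2v_k^2\Big)\lesssim\cS\big(\gamma^2+K\bar\gamma^{2s}r^{1/5}\big).
\]
By \eqref{eq:elementary}, $K\lesssim\log(er)/\bar\gamma$. Since $2s-1\ge s+1$,
\[
K\bar\gamma^{2s}r^{1/5}\lesssim\bar\gamma\,h^sr^{1/5}\log^{s+1}(er)\lesssim\gamma\cdot rh^s .
\]
Thus $|\int f\,\rmd(\widehat\mu-\mu_\Sigma)|\lesssim(1+\sqrt{\cS})(\gamma+rh^s)$ for all $f\in\cF_s$ simultaneously. Taking expectations proves \eqref{eq:upper2}.
\myendproof

\subsection{Proof of Theorem \ref{th:lower}}
\label{sec:lower}

The first inequality of the theorem is the Cauchy--Schwarz inequality. For the others we use the method of two priors. Suppose that a functional $T(\Sigma)$ has means $t_0,t_1$ and standard deviations at most $\varsigma$ under two priors. Let $\mathbb P_0,\mathbb P_1$ be the resulting marginal laws of the sample. Integrating the inequality $|\check T-t_0|+|\check T-t_1|\ge|t_1-t_0|$ with respect to $\min\{\mathbb P_0,\mathbb P_1\}$, we get
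\begin{equation}
\label{eq:twopriors}
\sup_\Sigma\E|\check T-T(\Sigma)|\ge\frac{|t_1-t_0|}2\big(1-\TV(\mathbb P_0,\mathbb P_1)\big)-\varsigma .
\end{equation}

\step{Step 1: the parametric term.}
Take $\Sigma=I_d/2$ and $\Sigma=(1/2+c/\sqrt{nd})I_d$ with a small constant $c$. The Kullback--Leibler divergence between the samples is at most $Cc^2$, and the traces differ by $c\sqrt{d/n}$. By Pinsker's inequality and \eqref{eq:twopriors}, the risk for $f(x)=x$ is at least of order $\gamma$. The same then holds for the risk in $\sum_j|\check\sigma_j-\sigma_j|$. If $r$ is bounded, then $rh^s\lesssim rh\lesssim\gamma$, and we are done. From now on, $r$ exceeds a large absolute constant.

\step{Step 2: indistinguishable priors.}
Let $d=p+q$ with $p\ge1$, let $b>0$, and let $\pi$ be a probability measure on $[-a,a]$ with $a<1$. Draw $\xi_1,\dots,\xi_q$ independently from $\pi$. Independently of them, draw a uniformly distributed orthonormal system $\bu_1,\dots,\bu_q$. Put
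\begin{equation}
\label{eq:prior}
\Sigma=b\Big(I_d+\sum_{j=1}^q\xi_j\bu_j\bu_j^\top\Big),
\end{equation}
and let $\mathbb P_\pi$ be the marginal law of $n$ observations from $\mathcal N({\bf 0},\Sigma)$. The following lemma is proved in Appendix \ref{app:spikes}.

\begin{Lem}
\label{lem:spikes}
Suppose that $\pi_0$ and $\pi_1$ have the same moments of orders less than $m$, and that $\lambda=a^2\max\{1,n/p\}<1$. Then
\[
\TV(\mathbb P_{\pi_0},\mathbb P_{\pi_1})\le\frac q{\sqrt{1-\lambda}}\,\varrho^{m/2},\qquad\text{where}\quad\varrho=\min\left\{\lambda,\frac{a^2(n+2m)}p\right\}.
\]
\end{Lem}

We choose
\begin{equation}
\label{eq:choice}
p=\lceil d/2\rceil,\qquad b=\frac12,\qquad a=\frac12\min\Big\{1,\sqrt{p/n}\Big\},\qquad m=\left\lceil\frac{50\log(er)}{\log(2+\gamma)}\right\rceil .
\end{equation}
Then $I_d/4\preceq\Sigma\preceq I_d$, $\lambda=1/4$, $45\le m\lesssim\log r$, and $a/m\gtrsim h$.

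We claim that $\varrho\le(2+\gamma)^{-1/2}$. For $\gamma\le14$, this follows from $\varrho\le1/4$. For $\gamma>14$, we use $p\ge r/4$ and $2m\le\sqrt r$ to get $\varrho\le\gamma^{-2}+r^{-1/2}\le2/\gamma$, which suffices. Hence the total variation distance is at most $2q(er)^{-12}\le1/2$.

\step{Step 3: separating the priors.}
Let $J$ be uniform on $\{0,\dots,m-1\}$, and put $y_i=\cos((2J+i)\pi/m)$ for $i=0,1$. The average of a trigonometric polynomial of degree less than $m$ over $m$ equally spaced points does not depend on their shift. So the laws $\pi_i$ of $ay_i$ have the same moments of orders less than $m$. On the other hand, $T_m(y_0)=1$ and $T_m(y_1)=-1$.

Fix a smooth function $\chi$ with values in $[0,1]$ that equals one on $[-1/4,1/4]$ and vanishes outside $[-1/2,1/2]$. Put
\[
f(x)=c_s\Big(\frac am\Big)^s(\chi T_m)\Big(\frac{2x-1}a\Big).
\]
On $[-1/2,1/2]$, the $l$-th derivative of $T_m$ is at most $C_lm^l$ in absolute value. Hence $f\in\cF_s$ if $c_s$ is small.

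Since $m\ge45$, we have $|y_0|\le1/4$ with probability at least $1/10$. The means of $\Tr f(\Sigma)$ under the two priors thus differ by at least $c_s(a/m)^sq/10$. The standard deviations are at most $c_s(a/m)^s\sqrt q$. As $q$ is large, \eqref{eq:twopriors} bounds the risk from below by $cq(a/m)^s\gtrsim rh^s$. Together with Step 1, this proves the claim on functionals.

For $s=1$, the function $f$ is $1$-Lipschitz on $\R$. So the estimator $\check T=\sum_{j\le d}f(\check\sigma_j)$ has error at most $\sum_{j\le d}|\check\sigma_j-\sigma_j|$. The risk in the latter loss is therefore at least of order $rh$.
\myendproof

\subsection{Proof of Corollary \ref{co:w1}}

Take $r=d$. Both upper bounds follow from \eqref{eq:upper1} and the Cauchy--Schwarz inequality, because $\|\Sigma-I_d/2\|_*=\sum_{j\le d}|\sigma_j-1/2|$. The first lower bound is part of Theorem \ref{th:lower}.

For the second, we use a standard consequence of the Hahn--Banach theorem \citep{lns99,cailow11}. For any continuous $f$ on a compact interval $I$, there are probability measures $\pi_0,\pi_1$ on $I$ with the same moments of orders less than $m$ such that
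\begin{equation}
\label{eq:duality}
\int f\,\rmd(\pi_1-\pi_0)=2E_{m-1}(f;I).
\end{equation}
Apply this to $f(x)=|x|$ on $[-a,a]$, with the parameters \eqref{eq:choice}. By Bernstein's theorem, $E_{m-1}(|x|;[-a,a])\gtrsim a/m$. Under \eqref{eq:prior}, we have $\|\Sigma-I_d/2\|_*=\sum_j|\xi_j|/2$. Its two means differ by at least $cqa/m$, and its standard deviations are at most $a\sqrt q$. Since $m\lesssim\log d$, the bound \eqref{eq:twopriors} gives the claim for large $d$. For bounded $d$, use the two matrices from Step 1 of Section \ref{sec:lower}.
\myendproof

\subsection{Proof of Theorem \ref{th:exact}}

In this proof, constants may also depend on $\beta$, $\eps$ and $f$. Note that $\kappa=o(\log d)$. Also, $\kappa=2+2\log n/\log(d/n)=o(\sqrt n)$.

\step{Step 1: the upper bound.}
Let $Q$ be the best approximation of $f$ on $[\beta,1]$ of degree at most $k=\lfloor(1-\eps)\kappa\rfloor$. It is bounded by a constant on $[\beta,1]$. By Bernstein's growth bound for polynomials, it is bounded by $C^{k+1}$ on $[0,4]$. Hence $Q=Q(0)+\sum_{l\le k}c_lP_l$ with $|c_l|\le2C^{k+1}$.

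Take $\check T=Q(0)+d^{-1}\sum_lc_lU(P_l)$. Its bias is at most $E_k(f;[\beta,1])$. By Lemma \ref{lem:cheb} with $r=d$, its standard deviation is at most
\[
\frac{C^{k+1}}d\Big(\frac dn\Big)^{k/2}\le d^{-\eps+o(1)} .
\]

\step{Step 2: the lower bound.}
Use the prior \eqref{eq:prior} with $b=1$, $a=1-\beta$, $p=\lceil\eps d/2\rceil$ and $m=\lfloor(1+\eps)\kappa\rfloor+1$. Let the laws of $1+\xi_j$ be the two measures given by \eqref{eq:duality} on $I=[\beta,1]$. For large $n$, we have $m\le n\le p$. Lemma \ref{lem:spikes} then gives
\[
\TV(\mathbb P_{\pi_0},\mathbb P_{\pi_1})\le Cd\Big(\frac{6n}{\eps d}\Big)^{m/2}\le d^{-\eps+o(1)}.
\]
The means of $d^{-1}\Tr f(\Sigma)$ differ by $2(q/d)E_{m-1}(f;I)$, where $q/d\ge1-\eps$. The standard deviations are at most $C/\sqrt d$. The lower bound now follows from \eqref{eq:twopriors}, and it involves only Gaussian laws.

Finally, if $n=d^{\theta+o(1)}$, then $\kappa\to2/(1-\theta)$. When this limit is not an integer, the two degrees in the theorem eventually coincide for small $\eps$. It remains to let $\eps\to0$.
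\myendproof

\appendix

\section{Proof of Lemma \ref{lem:cheb}}
\label{app:cheb}

The polynomial $g(x)=P_k(x^2)$ has degree $2k$ and is bounded by $2$ on $[-2,2]$. By Bernstein's growth bound, $|g|\le2e^{Ck\eta}$ at complex points within distance $\eta\le1/2$ of $[-1,1]$. For $m\le k$, Cauchy's estimate with $\eta=m/(2k)$ gives $M_m/m!\le(Ck/m)^m$.

Insert this into Proposition \ref{prop:variance}, and use $(r+2m)^m\le(2r)^m+(4m)^m$. For some $C_0=C_0(\alpha)\ge1$,
\[
\Var\big(U(P_k)\big)\le\sum_{m=1}^k\Big(\frac{C_0k\gamma}m\Big)^{2m}+\sum_{m=1}^k\Big(\frac{Ck^2}{nm}\Big)^m .
\]
Since $(k/m)^m\le\binom km$, the first sum is at most
\[
\big((1+C_0\gamma)^k-1\big)^2\le\min\{1,C_0k\gamma\}^2(1+C_0\gamma)^{2k}\le C_0^2v_k^2 .
\]
The second sum is at most $e^{Ck^2/n}-1$. For $k\le\sqrt n$, this is at most of order $k^2/n\le\min\{1,k\gamma\}^2\le v_k^2$.
\myendproof

\section{Proof of Lemma \ref{lem:inverse}}
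\label{app:inverse}

Put $\eta=1/K$ and $\mathcal E=\sum_{k\le K}\Delta_k^2/k^2$. We change the variable to $t\in[0,\pi/3]$ by $x=2-2\cos t$, so that $x\asymp t^2$. Let $\nu$ and $\widehat\nu$ be the images of $\mu_\Sigma$ and $\widehat\mu$. Let $t_j$ and $\widehat t_j$ correspond to $\sigma_j$ and $\widehat\sigma_j$. By \eqref{eq:quantiles}, at most $2\widehat\mu([x,1])$ of the $\widehat\sigma_j$ lie in $[x,1]$, so $\sum_j\widehat\sigma_j\le2r$. We also have
\begin{equation}
\label{eq:angle}
|\sigma_j-\widehat\sigma_j|\le2\max\{t_j,\widehat t_j\}\,|t_j-\widehat t_j| .
\end{equation}

\step{Step 1: smoothing the counting functions.}
Let $\ell=\lfloor K/4\rfloor+1$. Let $J(u)$ be the multiple of $(\sin(\ell u/2)/\sin(u/2))^8$ whose integral over $[-\pi,\pi]$ equals one. It is an even nonnegative trigonometric polynomial of degree at most $K$, and
\begin{equation}
\label{eq:kernel}
J(u)+\eta|J'(u)|\lesssim\eta^{-1}(1+|u|/\eta)^{-8},\qquad|u|\le\pi .
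\end{equation}
Consider the function $N(y)=(\nu-\widehat\nu)\{t>y\}$ on $(0,\pi)$, extended to be odd and $2\pi$-periodic. We have $\int_0^\pi N(y)\sin ky\,\rmd y=-\Delta_k/k$. By Parseval's identity, the convolution $D=N*J$ satisfies
\begin{equation}
\label{eq:parseval}
\int_0^\pi D(y)^2\,\rmd y\le\mathcal E .
\end{equation}
Moreover, $D(y)=\int\phi(t,y)\,\rmd(\nu-\widehat\nu)(t)$, where $\phi(t,y)=\int_0^t\big(J(y-u)-J(y+u)\big)\rmd u$.

We claim that, for $\eta\le L\le y\le\pi/3$,
\begin{equation}
\label{eq:sandwich}
{\bf 1}\{t\ge y+L\}-w_L(t,y)\le\phi(t,y)\le{\bf 1}\{t>y-L\}+w_L(t,y),
\end{equation}
where
\[
w_L(t,y)=C\min\Big\{1,\frac{t^2}{\eta^2}\Big\}\left[\Big(\frac\eta y\Big)^7+\Big(\frac\eta{L+|y-t|}\Big)^7\right].
\]
If $t\le\eta$, the bound on $J'$ in \eqref{eq:kernel} gives $|\phi|\lesssim(t/\eta)^2(\eta/y)^8$, which suffices. If $t>\eta$, write $\phi=\int_{y-t}^yJ-\int_y^{y+t}J$. The second integral lies in $[0,C(\eta/y)^7]$, and the first lies in $[0,1]$. When $t\ge y+L$, the first is at least $1-C(\eta/y)^7-C(\eta/(t-y))^7$. When $t\le y-L$, it is at most $C(\eta/(y-t))^7$. This proves \eqref{eq:sandwich}.

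Put $W_L(y)=\int w_L(t,y)\,\rmd(\nu+\widehat\nu)(t)$. Using $y^2\le2t^2+2(y-t)^2$, we find that $\int_L^{\pi/3}y^2w_L(t,y)\,\rmd y\lesssim t^2\eta^5L^{-4}$. Hence
\begin{equation}
\label{eq:tails}
\int_L^{\pi/3}y^2W_L(y)\,\rmd y\lesssim r\eta^5L^{-4}.
\end{equation}

\step{Step 2: counting the displaced eigenvalues.}
By \eqref{eq:angle}, the indices with $|t_j-\widehat t_j|<4\eta$ contribute at most $Cr\eta^2$ to $\|\widehat\bsigma-\bsigma\|^2$. We now treat the indices with $t_j-\widehat t_j\ge4\eta$.

For $L\in\{\eta,2\eta,4\eta,\dots\}$, let $\mathcal J_L=\{j:4L\le t_j-\widehat t_j<8L\}$. For $j\in\mathcal J_L$, put $I_j=[\widehat t_j+L,t_j-L]$. This interval has length at least $2L$, and its points satisfy $y\ge\max\{L,t_j/8\}$. Let $n_L(y)$ be the number of $j\in\mathcal J_L$ with $y\in I_j$.

Suppose that $n_L(y)\ge1$, and let $j_1\le j_2$ be the smallest and the largest of these indices. Then $\nu\{t\ge y+L\}\ge j_2$ and $\widehat\nu\{t>y-L\}\le j_1-1/2$. By \eqref{eq:sandwich},
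\begin{equation}
\label{eq:count}
|D(y)|+W_L(y)\ge j_2-j_1+1/2\ge n_L(y)/2 .
\end{equation}
Let $A_L=\{y:n_L(y)>4W_L(y)\}$. On this set, \eqref{eq:count} gives $n_L\le n_L^2\le16D^2$. Call $j\in\mathcal J_L$ exceptional if $I_j\cap A_L$ has length at least $L$.

\step{Step 3: summing over the scales.}
By \eqref{eq:parseval}, the number of exceptional indices in $\mathcal J_L$ is at most $L^{-1}\int_{A_L}n_L\le16\mathcal E/L$. In particular, there are none unless $L\le16\mathcal E$. Each of them contributes at most $CL^2$ to $\|\widehat\bsigma-\bsigma\|^2$. Their total contribution is thus at most $C\mathcal E\sum_{L\le16\mathcal E}L\lesssim\mathcal E^2$.

For the other indices in $\mathcal J_L$, the set $I_j\setminus A_L$ has length at least $L$. By \eqref{eq:angle} and \eqref{eq:tails}, they contribute at most of order
\[
L^2\sum_jt_j^2\lesssim L\int_{A_L^c}y^2n_L(y)\,\rmd y\le4L\int_L^{\pi/3}y^2W_L(y)\,\rmd y\lesssim r\eta^5L^{-3}.
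\]
The sum of these bounds over $L$ is at most $Cr\eta^2$.

The indices with $\widehat t_j-t_j\ge4\eta$ are treated in the same way, with the two measures exchanged. In that case \eqref{eq:count} follows from $\widehat\nu\{t\ge y+L\}\ge j_2-1/2$ and $\nu\{t>y-L\}\le j_1-1$. Altogether, $\|\widehat\bsigma-\bsigma\|^2\lesssim r\eta^2+\mathcal E^2$.
\myendproof

\section{Proof of Lemma \ref{lem:spikes}}
\label{app:spikes}

By rescaling, we may take $b=1$.

\step{Step 1: reduction to one eigenvalue.}
For $0\le j\le q$, let $\mathbb P^{(j)}$ be the law of the sample when $\xi_1,\dots,\xi_j$ are drawn from $\pi_1$ and the other $\xi_l$ from $\pi_0$. By the triangle inequality, it suffices to show that
\[
\TV(\mathbb P^{(j-1)},\mathbb P^{(j)})\le(1-\lambda)^{-1/2}\varrho^{m/2}\qquad\text{for each }j .
\]
Reveal $(\xi_l,\bu_l)$ for all $l\ne j$. This can only increase the distance. Given these variables, $\bu_j$ is uniform on the unit sphere of a known subspace of dimension $p+1$. The components of the data orthogonal to that subspace are independent of the rest, and have the same law in both cases.

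We are left with $n$ observations from $\mathcal N({\bf 0},I_{p+1}+\xi\bu\bu^\top)$, where $\bu$ is uniform on the sphere and $\xi$ has law $\pi_0$ or $\pi_1$.

\step{Step 2: the rank-one computation.}
Let $\Lambda_{\xi,\bu}$ be the likelihood ratio of these observations with respect to the standard Gaussian law, and let $\E_0$ denote expectation under that law. A Gaussian integration, standard in the detection of spikes \citep[see, e.g.,][]{cmw15}, gives
\[
\E_0\,\Lambda_{\xi,\bu}\Lambda_{\xi',\bu'}=\big(1-\xi\xi'(\bu^\top\bu')^2\big)^{-n/2}=\sum_{l\ge0}\frac{\prod_{i<l}(n+2i)}{2^l\,l!}\,(\xi\xi')^l(\bu^\top\bu')^{2l}
\]
for $|\xi|,|\xi'|<1$. For independent uniform vectors $\bu$ and $\bu'$,
\[
\E(\bu^\top\bu')^{2l}=\frac{(2l-1)!!}{\prod_{i<l}(p+1+2i)},\qquad(2l-1)!!\le2^l\,l! .
\]
Let $\Lambda_0$ and $\Lambda_1$ be the averages of $\Lambda_{\xi,\bu}$ under the two priors. The moments of orders less than $m$ cancel, so
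\[
\E_0(\Lambda_0-\Lambda_1)^2\le\sum_{l\ge m}\Big(\int\xi^l\,\rmd(\pi_0-\pi_1)\Big)^2\prod_{i<l}\frac{n+2i}{p+1+2i}\le4\sum_{l\ge m}\prod_{i<l}\frac{a^2(n+2i)}{p+1+2i}.
\]
Every factor in the last product is at most $\lambda$, and the first $m$ factors are at most $\varrho$. The right-hand side is therefore at most $4\varrho^m/(1-\lambda)$. The total variation distance equals $\E_0|\Lambda_0-\Lambda_1|/2$, so the Cauchy--Schwarz inequality completes the proof.
\myendproof

\end{document}
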